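# Subadjunction for closed positive currents with arbitrary singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We prove Kawamata's subadjunction theorem for an arbitrary closed positive $(1,1)$-current on a compact complex manifold, and more generally on a compact klt space. No projectivity, Kähler or rationality assumption is made. The minimal center is normal with rational singularities, and its adjoint class contains uniformly klt currents with arbitrarily small negative part. The negative part can be removed when the singularities are analytic. An example on a projective threefold shows that in general it cannot.*

## §0 Introduction

Let $\Theta$ be a closed positive $(1,1)$-current on a compact complex manifold $X$, with local potential $\varphi$. Its *critical exponent* $C_x(X,\Theta)$ is the supremum of the $c\ge 0$ for which $e^{-c\varphi}$ is integrable near $x$. Suppose that $X$ is projective and $\Theta$ is a log canonical $\mathbb Q$-divisor. Kawamata's theorem [16] then says that a minimal center $W$ is normal, and that $(K_X+\Theta)|_W-K_W$ becomes the class of a klt boundary after adding any small ample class.

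Berndtsson and Păun [3] proved a version for currents with *analytic singularities* and rational class, with $X$ projective and $W$ smooth. They found a positive current in this class which is a limit of currents of critical exponent at least $1$. In their Remark 1.4.11 they raised the problem of removing the hypothesis of analytic singularities.

Later work went in other directions. The sequel [4] treats exceptional centers of divisors on singular projective varieties. Fujino and Gongyo [11] removed the ample perturbation for projective log canonical pairs, and Hacon and Păun [15] treated generalized pairs on Kähler varieties. In all these results the singularities are described by a divisor on one resolution. For general psh weights on manifolds, Kim and Kollár [17] showed that the non-integrability locus of a log canonical weight is locally that of a log canonical divisor, hence seminormal. As they point out, that divisor need not have the same non-maximal centers.

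We solve the problem of [3] in the following framework. The reader may keep in mind the case where $X$ is smooth and $\Delta=0$.

a) $X$ is a compact irreducible normal complex space of dimension $n$, with a Hermitian metric $\omega$, and $\Delta$ is an effective $\mathbb Q$-divisor such that $(X,\Delta)$ is klt.

b) $\Theta=\theta+dd^c\varphi$ is *any* closed positive $(1,1)$-current with local psh potentials. Here $\theta$ is smooth with local potentials, and $\varphi\le0$.

Fix a smooth metric $h$ on a line bundle $m(K_X+\Delta)$, and let $\alpha$ be the curvature form of $h^{1/m}$. If $\xi$ is a local generator, the measure $\mu_0=|\xi|_h^{-2/m}|\xi\wedge\bar\xi|^{1/m}$ is globally defined and finite. For a quasi-psh function $\psi$ put
$$C_x(\psi)=\sup\{c\ge0:\ e^{-c\psi}\in L^1(\mu_0)\text{ near }x\},\qquad C_x(X,\Theta)=C_x(\varphi).$$
We call $x$ an *lc point* if $C_x(\varphi)\ge1$. For an analytic set $Z\subsetneq X$, let $\psi_Z\le 0$ be a quasi-psh function equal to $\log|\mathcal I_Z|^2+O(1)$.

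An irreducible analytic set $W\subsetneq X$ is a **center** if it contains an lc point and
$$C_y(\varphi+\eta\psi_W)<1\qquad\text{for all }y\in W\text{ and all }\eta>0.$$
We also count $X$ as a center if it has an lc point. For analytic singularities these are the usual log canonical centers. The definition is modelled on Schwede's centers of $F$-purity [20].

On $W_{\rm reg}$ put $\sigma=\omega^{\dim W}$ and $\beta=(\alpha+\theta)|_W+\operatorname{Ric}(\omega|_W)$. The form $\beta$ represents $(K_X+\Delta+\{\Theta\})|_W-K_W$. The *adjoint class* of $W$ consists of the currents $T=\beta+dd^cu$ on $W_{\rm reg}$ with $u$ quasi-psh and bounded above. For any $x\in W$, smooth or not, set
$$C_x(W,T)=\sup\{c\ge0:\ e^{-cu}\in L^1(\sigma)\text{ near }x\}.$$
For smooth $W$ these are the usual notions. In general $C_x(W,T)>1$ is the klt condition.

**0.1 Main Theorem.** *Assume a) and b).*

1. *Let $W\ne X$ be a center. Its adjoint class contains a positive current $\Theta_W$, which is the weak limit of currents $\Theta_W^{(\varepsilon)}\ge-\varepsilon\omega$ of the same class satisfying $C_x(W,\Theta_W^{(\varepsilon)})\ge1$ at every lc point $x\in W$.*

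2. *Suppose $C_x(X,\Theta)=1$. There is a smallest center $W$ through $x$, and $W\neq X$. It is normal and has rational singularities at $x$. Moreover there is $t>0$, independent of $\varepsilon$, such that*
$$C_x(W,\Theta_W^{(\varepsilon)})\ge1+t\qquad\text{for all }\varepsilon>0.$$

3. *In the situation of (2) we also have $C_x(W,\Theta_W)>1$ in each of the following cases:*
   - *(i) $\Theta$ has analytic singularities in a neighbourhood of $W$;*
   - *(ii) the adjoint class contains a current $\geq c\,\omega$ with $c>0$.*

In (i) we mean that, on a modification of a neighbourhood of $W$, the function $\varphi$ is locally $\sum b_i\log|y_i|^2$ plus a bounded function. If $\omega$ is Kähler, the currents $\Theta_W^{(\varepsilon)}+\varepsilon\omega$ are closed and positive, as in [3].

One would like to have (3) without any condition. This is false, so the loss $\varepsilon\omega$ in (2) is necessary.

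**0.2 Theorem.** *There are a projective threefold $X$ and smooth subvarieties $\Gamma\subset W\subset X$, of dimensions $1$ and $2$, with the following property. For each integer $m\geq1$ there is a closed positive current $\Theta$ with integral class, lc everywhere, such that $W$ is the smallest center through each of its points and the only positive current in the adjoint class is $m[\Gamma]$. That current has critical exponent $1/m$ along $\Gamma$.*

Let us describe the proof. Put $\mu_s=e^{-s\varphi}\mu_0$. For a measure $\nu$ and an open set $D$, write
$$K_\nu(D,z)=\sup\Big\{|f(z)|^2:\ f\in\mathcal O(D),\ \int_D|f|^2d\nu\le1\Big\}.$$
The main step is the next statement, in which $d_S$ is the distance to $S$.

**0.3 Theorem.** *Let $W\neq X$ be a center of dimension $k\ge1$, with singular locus $S$. There are constants $C,r_0>0$ such that, for every small $\delta>0$, there exist $s\in(1-\delta,1)$ and a quasi-psh function $w$ on $W_{\rm reg}$, bounded above, with $\beta+dd^cw\ge-C\delta\omega$ and*
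$$e^{-w(z)}\le C\,d_S(z)^{-C\delta}\sup_{0<\rho<C\delta}\frac{\mu_s(B(z,\rho))}{\rho^{2k}},\qquad e^{w(z)}\le C\,K_{\mu_s}(B(z,r_0),z).$$

To construct $w$, we take the Bergman kernel of a thin box around $z$, multiply it by the volume of the box along $W$, and minimize over its size. The logarithm of the result is psh by theorems of Berndtsson [1] and Kiselman [18]. Since $W$ is a center, changing the shape of the box costs only $O(\delta)$, so the local functions glue. This scheme is inspired by Demailly's regularization of currents [7], [8]. Integrability then follows from the Hardy–Littlewood maximal inequality. The construction uses neither a resolution of $\Theta$ nor tie-breaking.

**Notations and conventions.**

- We take $dd^c=\frac{i}{2\pi}\partial\bar\partial$. A *chart* is an open subset of $X$ cut out by a ball in a local embedding, with all data defined on a larger ball.
- We fix a distance on $X$, of diameter at most $1$, comparable in each chart to the Euclidean one. We put $d_\emptyset=1$. If a tuple $g$ of holomorphic functions has zero set $Z$, then locally $c\,d_Z^L\le|g|\le Cd_Z$ for some $L$ (Łojasiewicz).
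- $\mathcal I(\psi)$ is the sheaf of germs $f$ with $|f|^2e^{-\psi}\in L^1(\mu_0)$. It is nonzero and coherent, by Nadel's theorem on a log resolution of $(X,\Delta)$.
- We put $N(\psi)=\{x:C_x(\psi)<1\}$ and $N=N(\varphi)$. These sets are analytic by Theorem 2.1, whose proof uses only §1.1.
- The theorems of Hörmander, Nadel and Skoda are used in the forms given in [9].

## §1. Proof of the main result

### §1.1 Local estimates

A measure on a chart $\Omega$ is *admissible* if it equals $e^{-\phi}|\xi\wedge\bar\xi|^{1/m}$ with $\phi$ psh and bounded above. Each measure $e^{-\psi}\mu_0$ with $\psi$ quasi-psh is admissible up to a bounded positive factor.

An admissible measure $\nu$ dominates $c\,\omega^n$, since the $m$-th powers of the coordinate $n$-forms are holomorphic multiples of $\xi$. Hence $L^2(\nu)$ bounds on holomorphic functions give local uniform bounds. By normality, $L^2(\nu)$ holomorphic functions also extend across nowhere dense analytic sets.

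After removing the zero set $H$ of a suitable holomorphic function, $\Omega$ becomes a Stein manifold on which $\nu$ is the square of a nowhere vanishing holomorphic $n$-form times $e^{-\phi'}$, with $\phi'$ psh. This allows us to use $L^2$ theory on $X$.

Fix a smooth function $0\le\chi\le1$, equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$.

**1.1.1 Lemma.** *Let $D\subset\Omega$ be a connected Stein open set and $\nu$ an admissible measure. Let $a,b$ be functions of the form $\log|g|^2$, with $g\not\equiv0$ a bounded holomorphic tuple on $D$. Let $\psi$ be psh and bounded above, let $\eta>0$, and let $f\in L^2(\nu)$ be holomorphic on $\{a<b\}$. If the right side below is finite, there is $F\in\mathcal O(D)$ with*
$$\int_D|F-\chi(a-b)f|^2\,\frac{e^{-\psi}\,d\nu}{(e^a+e^b)^{\eta}}\le\frac C\eta\int_{\{-2<a-b<-1\}}|f|^2e^{-\psi-\eta b}\,d\nu .$$

*Proof.* Enlarge $H$ so that $a,b$ are smooth on $D\setminus H$. There we have
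$$i\partial\bar\partial\log(e^a+e^b)\ge\frac{e^{a+b}}{(e^a+e^b)^2}\,i\partial(a-b)\wedge\bar\partial(a-b).$$
Solve $\bar\partial v=f\chi'(a-b)\,\bar\partial(a-b)$ by Hörmander's estimate with the weight $\phi'+\psi+\eta\log(e^a+e^b)$. The function $F=\chi(a-b)f-v$ lies in $L^2(\nu)$, so it extends to $D$. ∎

**1.1.2 Lemma.** *Let $P$ be a connected Stein manifold, $\mathcal D\subset P\times\Omega$ a Stein open set, and $z:P\to\Omega$ a holomorphic map with graph in $\mathcal D$. For admissible $\nu$, the function $t\mapsto\log K_\nu(\mathcal D_t,z(t))$ is psh or identically $-\infty$.*

*Proof.* For smooth $X$ this is Berndtsson's theorem [1]. In general we follow the argument of Guan and Zhou [14]. Upper semicontinuity follows from Montel's theorem and Fatou's lemma. So it is enough to prove the mean value inequality when $P$ is the unit disc.

Let $f$ be extremal on $\mathcal D_0$, of norm $1$. Apply the Ohsawa–Takegoshi theorem with optimal constant [5], [14] on the Stein manifold $\mathcal D\setminus(P\times H)$. It gives an extension $F$ with $\frac1\pi\int_P\|F(t,\cdot)\|^2d\lambda(t)\le1$, and $F$ extends to $\mathcal D$. Now
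$$\log K_\nu(\mathcal D_t,z(t))\ge\log|F(t,z(t))|^2-\log\|F(t,\cdot)\|^2 .$$
Average over $P$ and use Jensen's inequality. ∎

The next monotonicity property is of the kind found in [2] and [12].

**1.1.3 Lemma.** *Let $D,\nu$ and $a=\log|g|^2$ be as in 1.1.1. Suppose that $g(z)=0$ and that $e^{-\delta a}$ is not $\nu$-integrable near $z$, where $\delta>0$. Then $\log K_\nu(D\cap\{a<t\},z)+\delta t$ is a nondecreasing function of $t\in\mathbb R$.*

*Proof.* Let $t\le0$, and let $f\in L^2(\nu)$ be holomorphic on $\{a<t\}$. Apply 1.1.1 with $b=t$ and $\psi=\delta a$. Non-integrability forces $F(z)=f(z)$, and $\|F\|^2\le C_\eta e^{-(\delta+\eta)t}\|f\|^2$. Thus $\log K_\nu(D\cap\{a<t\},z)+(\delta+\eta)t$ is bounded above as $t\to-\infty$. It is convex by 1.1.2, hence nondecreasing. Let $\eta\to0$. ∎

Finally we need a weighted maximal inequality. Let $W$ be irreducible of dimension $k\ge1$, and let $U'\Subset U$ be open in $X$. For a measure $\mu$ put $\mathcal M\mu(z)=\sup\rho^{-2k}\mu(B(z,\rho))$, the supremum being over $0<\rho<\operatorname{dist}(U',X\setminus U)$.

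**1.1.4 Lemma.** *Let $Z\subsetneq W$ be analytic, possibly empty. There is $L\ge1$ such that, for all small $\eta\ge0$, all $0<q<1$ and all $\mu$,*
$$\int_{W\cap U'}(\mathcal M\mu)^q\,d_Z^{-\eta}\,d\sigma\le C_q\Big(\int_Ud_Z^{-L\eta}\,d\mu\Big)^q .$$

*Proof.* We have $\sigma(B(z,\rho))\le C\rho^{2k}$ by Lelong's monotonicity formula. A resolution of $W$ shows that $d_Z^{-\eta_1}\in L^1(\sigma)$ for some $\eta_1>0$. Put $L=\max(1,2k/\eta_1)$. For $\eta\le\eta_1$ we claim that
$$\int_{W\cap B(z,5\rho)}d_Z^{-\eta}\,d\sigma\le C\rho^{2k}\inf_{B(z,\rho)}d_Z^{-L\eta}.$$
This is clear if $d_Z(z)\ge10\rho$. Otherwise $d_Z\le11\rho$ on $B(z,\rho)$, and Hölder's inequality bounds the left side by $C\rho^{2k(1-\eta/\eta_1)}$.

By Vitali's lemma, $W\cap U'\cap\{\mathcal M\mu>\lambda\}$ is covered by balls $B(z_i,5\rho_i)$ such that the $B(z_i,\rho_i)$ are disjoint and $\lambda\rho_i^{2k}<\mu(B(z_i,\rho_i))$. Its measure for $d_Z^{-\eta}\sigma$ is therefore at most $C\lambda^{-1}\int_Ud_Z^{-L\eta}d\mu$. Since $d_Z^{-\eta}\sigma$ is finite, integration in $\lambda$ gives the result. ∎

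### §1.2 Construction of the metric

We prove Theorem 0.3. Constants are independent of $\delta$, $s$ and $z$.

By the definition of a center, $W$ is covered by the zero sets of $\mathcal I(s\varphi+\delta\psi_W)$, $s<1$, which increase with $s$. By Baire's theorem one of them contains $W$. So we can fix $s\in(1-\delta,1)$ such that
$$e^{-\delta\psi_W}\text{ is not }\mu_s\text{-integrable near any point of }W.\tag{1}$$

**Step 1. Charts.** Let $\pi:\widetilde W\to W$ be a resolution obtained by blowing up over $S$. We take it to principalize the ideal of $S$ and the image of $\pi^*\Omega^k_W\to K_{\widetilde W}$. Then the Gauss map $z\mapsto T_zW$ extends holomorphically to $\widetilde W$, and $\beta$ extends smoothly. Also $\pi^*\sigma$ is a smooth volume form times $|s_R|^2$, for an effective divisor $R$ lying over $S$.

Choose an effective divisor $E$ with support $\pi^{-1}(S)$ such that $-E$ is relatively ample. For a suitable metric, $\ell=\log|s_E|^2$ satisfies $C\log d_S-C\le\ell\le0$, and $\widetilde\omega=C\omega+dd^c\ell$ extends from $W_{\rm reg}$ to a Hermitian metric on $\widetilde W$. If $W$ is smooth, take $E=0$ and $\ell=0$.

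Cover $\widetilde W$ by finitely many coordinate balls $V_j$, each with the following data, defined near $\overline V_j$:

- a chart $\Omega_j\subset\mathbb C^{n_j}$ containing $\pi(\overline V_j)$, and generators $g_j$ of the ideal of $W$ in the ambient ball;
- a linear map $p_j:\mathbb C^{n_j}\to\mathbb C^k$ with $|v|\le2|p_jv|$ for all $v\in T_zW$ and $z\in V_j\setminus E$;
- a local equation $e_j$ of $E$ with $|e_j|\le1$.

At a regular point of $W$, the kernel of $dg_j$ is $T_zW$. The common zeros on $W$ of its minors of order $n_j-k$ form $S$. By the Nullstellensatz, after replacing $E$ by a multiple we have
$$\operatorname{dist}(v,T_zW)\le C|e_j(z)|^{-1}|d_zg_j(v)|\qquad(v\in\mathbb C^{n_j},\ z\in V_j\setminus E).\tag{2}$$

Define $J_j$ by $p_j^*d\lambda=J_j\sigma$. It is smooth and positive on $\overline V_j$, and $dd^c\log J_j=\operatorname{Ric}(\omega|_W)$. Choose potentials $\gamma_j$ of $\alpha+s\theta$ on $\Omega_j$, bounded in $C^1$, such that $\nu_j=e^{-\gamma_j}\mu_s$ is admissible.

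**Step 2. Boxes.** Let $z\in V_j\setminus E$, let $\mathcal E\subset\mathbb C^k$ be a Hermitian ellipsoid centered at $0$, and let $r>0$. Put
$$D_j(z,\mathcal E,r)=\{y\in\Omega_j:\ p_j(y-z)\in\mathcal E,\ |g_j(y)|<r\},$$
$$\Psi_j(z,\mathcal E,r)=\log K_{\nu_j}(D_j(z,\mathcal E,r),z)+\log\operatorname{vol}\mathcal E-\gamma_j(z)-\log J_j(z).$$
The kernel depends only on the connected component $D_j^\circ$ of $D_j$ containing $z$. With $\mathbb B$ the unit ball of $\mathbb C^k$, we abbreviate $\Psi_j(z,\rho)=\Psi_j(z,\rho\mathbb B,\rho^2)$. We claim that
$$\Psi_j(z,\mathcal E,r)\le\Psi_j(z,\rho\mathbb B,r')+2\delta\log(r'/r)\qquad\text{if }\mathcal E\subset\rho\mathbb B,\ r\le r'.\tag{3}$$

The dependence on $r$ is given by (1) and 1.1.3. For the dependence on $\mathcal E$, write $\mathcal E=\{\sum e^{-t_i}|\zeta_i|^2<1\}$ in unitary coordinates, and regard $\zeta_i$ as a function on $\Omega_j$ through $p_j(y-z)$. By 1.1.2, $\Psi_j$ is convex in $t_1$. The box contains $D'\cap\{|\zeta_1|^2<e^{t_1}/2\}$, where
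$$D'=\Big\{\sum_{i\geq 2}e^{-t_i}|\zeta_i|^2<1/2,\ |g_j|<r\Big\}.$$
The zero set of $\zeta_1$ meets $X_{\rm reg}$ arbitrarily close to $z$, so $|\zeta_1|^{-2}$ is not integrable near $z$. By 1.1.3 with exponent $1$, $\Psi_j$ stays bounded above as $t_1\to-\infty$. It is therefore nondecreasing in $t_1$, and likewise in each $t_i$. This proves (3).

Next suppose that $\rho<\delta|e_j(z)|$, $\mathcal E\subset\rho\mathbb B$ and $r\le\rho^2$. Let $y\in D_j(z,\mathcal E,r)$ satisfy $|y-z|\le4\rho$. Taylor's formula gives $|d_zg_j(y-z)|\le C\rho^2$, so by (2)
$$y-z=v+O(\delta\rho)\qquad\text{with }v\in T_zW.\tag{4}$$
Since $|v|\le2|p_jv|$, we get $|y-z|\le3\rho$ for small $\delta$. By connectedness, all points of $D_j^\circ$ satisfy $|y-z|\le3\rho$ and (4).

**Step 3. The local functions.** Define
$$w_j(z)=\inf_{0<\rho<\delta|e_j(z)|}\Psi_j(z,\rho).$$
Substitute $\rho=|\delta e_j(z)e^\tau|$ with $\operatorname{Re}\tau<0$. By 1.1.2, the function $\Psi_j+\gamma_j+\log J_j$ is psh in $(z,\tau)$ or identically $-\infty$. It does not depend on $\operatorname{Im}\tau$. By Kiselman's minimum principle [18], $w_j+\gamma_j+\log J_j$ is psh on $V_j\setminus E$ or identically $-\infty$. In the first case, since $1-s<\delta$,
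$$\beta+dd^cw_j\ge-C\delta\omega .$$

Testing the kernel with the constant function $1$ on $D_j^\circ$ gives
$$e^{-w_j(z)}\le C\sup_{0<\rho<C\delta}\rho^{-2k}\mu_s(B(z,\rho)).\tag{5}$$
For an upper bound take $\rho=\delta|e_j(z)|/2$. By (3), $w_j(z)\le\Psi_j(z,1)+4\delta\log(1/\rho)$. The box $D_j(z,\mathbb B,1)$ contains a ball $B(z,r_0)$ of fixed radius, and $\delta\log(1/\delta)$ is bounded. Hence
$$w_j(z)\le\log K_{\mu_s}(B(z,r_0),z)-2\delta\ell(z)+C.\tag{6}$$

**Step 4. Comparison.** We show that
$$w_i\le w_j+C\delta\qquad\text{on }(V_i\cap V_j)\setminus E.\tag{7}$$
At such a point $z$ let $\Lambda=dp_i\circ(dp_j|_{T_zW})^{-1}$, so that $|\det\Lambda|^2=J_i/J_j$. Fix a constant $A\ge1$ which bounds $\|\Lambda^{\pm1}\|$ and $|e_j/e_i|$ on all overlaps. Given $\rho<\delta|e_j(z)|$, put $\rho'=\rho/A$. Then $\rho'<\delta|e_i(z)|$.

On $D_j^\circ(z,\rho\mathbb B,\rho^2)$, formula (4) and Taylor's formula give
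$$p_i(y)-p_i(z)=\Lambda\,p_j(y-z)+O(\delta\rho).$$
There we also have $|g_i|\le C|g_j|$, since both tuples generate the ideal of $W$. So for a large constant $C_1$,
$$D_j^\circ(z,\mathcal E,r)\subset D_i(z,\rho'\mathbb B,\rho'^2),\qquad\text{where }\ \mathcal E=(1-C_1\delta)\rho'\Lambda^{-1}\mathbb B,\quad r=\rho'^2/C_1 .$$
On the smaller set, $\gamma_i$ and $\gamma_j$ vary by $O(\delta)$. Moreover
$$\operatorname{vol}(\mathcal E)/J_j=(1-C_1\delta)^{2k}\operatorname{vol}(\rho'\mathbb B)/J_i .$$
Bergman kernels decrease when the domain grows. Using this and then (3), we get
$$w_i(z)\le\Psi_i(z,\rho')\le\Psi_j(z,\mathcal E,r)+C\delta\le\Psi_j(z,\rho)+2\delta\log(C_1A^2)+C\delta .$$
Taking the infimum over $\rho$ proves (7).

The center $W$ meets the open set $X\setminus N$, on which $\mu_s$ is locally finite. By (5) and 1.1.4, some $w_j$ is not identically $-\infty$ when $\delta$ is small. By (7) and the connectedness of $W_{\rm reg}$, none of them is.

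**Step 5. Gluing.** Choose $\chi_j\in C_c^\infty(V_j)$ with $0\le\chi_j\le1$, such that the interiors of the sets $\{\chi_j=1\}$ cover $\widetilde W$. Put
$$w(z)=\max_{j:\,z\in V_j}\big(w_j(z)+C_2\delta\chi_j(z)\big)+C_3\delta\ell(z).$$
If $C_2$ exceeds the constant in (7), the $j$-th term can be dropped near $\partial V_j$. So $w$ is locally a finite maximum of quasi-psh functions. Since $dd^c\chi_j\ge-C\widetilde\omega$, a large $C_3\ge2$ gives $\beta+dd^cw\ge-C\delta\omega$.

The two estimates in 0.3 follow from (5) and (6). The second one shows that $w$ is bounded above. ∎

### §1.3 The minimal center

Say that an analytic germ $Z$ is *free* at $x$ if there is $\eta>0$ such that $d_Z^{-\eta}$ is $\mu_s$-integrable near $x$ for every $s<1$. Otherwise $Z$ is *critical* at $x$. A subset of a free germ is free.

For an analytic set $Z\subsetneq X$, freeness at $x$ means that $x\notin N(\varphi+\eta\psi_Z)$ for some $\eta>0$. Thus a center is an irreducible analytic set, not contained in $N$, which is critical at each of its points. By the Baire argument used for (1), it is enough that it be critical on a nonempty open subset of itself.

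The next lemma is a weak analytic form of the summation formula for multiplier ideals [21].

**1.3.1 Lemma.** *If $Z_1$ and $Z_2$ are critical at $x$, so is $Z_1\cap Z_2$.*

*Proof.* We may assume that both germs are proper. Let $a=\log|g_1|^2$ and $b=\log|g_2|^2$, where $g_i$ defines $Z_i$. Suppose that $Z_1\cap Z_2$ is free. Choose $\eta>0$ such that $(e^a+e^b)^{-3\eta}$ is $\mu_s$-integrable near $x$ for all $s<1$.

For each $s$, apply 1.1.1 near $x$ with $f=1$ and $\psi=\eta(a+b)$. We have $b\ge a$ on the support of $\chi(a-b)$, and $a\ge b-2$ on that of $1-\chi(a-b)$. Hence $|F|^2e^{-\eta b}$ and $|1-F|^2e^{-\eta a}$ are both $\mu_s$-integrable. One of $F$ and $1-F$ is nonzero at $x$, so one of $e^{-\eta a}$ and $e^{-\eta b}$ is $\mu_s$-integrable near $x$. The same alternative occurs along a sequence $s\to1$. So $Z_1$ or $Z_2$ is free, a contradiction. ∎

**1.3.2 Proposition.** *Let $x$ be an lc point. There is a smallest center $W$ through $x$. Every analytic subset of $X$ not containing $W$ is free at $x$. If $C_x(\varphi)=1$, then $W\ne X$.*

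*Proof.* We first show that an analytic set $Z\subsetneq X$ which is critical at $x$ contains a center through $x$. The analytic sets $N(\varphi+\eta\psi_Z)$ decrease as $\eta\to0$. Since $X$ is compact, they are equal to a fixed set $Z'$ for small $\eta$. This is the set of points where $Z$ is critical, and $x\in Z'\subset Z\cup N$.

Fix such an $\eta$. By Theorem 2.1 there is $M>0$ with
$$d_{Z'}^M\,e^{-s\eta\psi_Z}\in L^1(\mu_s)\qquad\text{for all }s<1.$$
Suppose $Z'$ were free at some $y\in Z'$, with exponent $\eta'$. Hölder's inequality would make $e^{-\lambda s\eta\psi_Z}$ integrable for $\mu_s$ near $y$, with $\lambda=\eta'/(M+\eta')$ independent of $s$. Then $Z$ would be free at $y$, which is false.

So $Z'$ is critical at each of its points. An irreducible component of $Z'$ through $x$ is therefore a center. It is not contained in $N$, so it lies in $Z$.

Now let $W$ be a center through $x$ of least dimension. If $Z\not\supset W$ were critical at $x$, then $Z\cap W$ would be critical by 1.3.1, and it would contain a smaller center through $x$. So every such $Z$ is free. In particular every center through $x$ contains $W$.

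Finally suppose $C_x(\varphi)=1$. Fix $c>1$ and let $Y\neq X$ be the zero set of $\mathcal I(c\varphi)$. Then $d_Y^Me^{-c\varphi}\in L^1(\mu_0)$ for some $M>0$. If $Y$ were free at $x$, Hölder's inequality would give $C_x(\varphi)\ge(1-\lambda)+\lambda c>1$ for some $\lambda>0$. Hence $W\subset Y$. ∎

**1.3.3 Proposition.** *The smallest center $W$ through an lc point $x$ is normal at $x$.*

*Proof.* We may assume that $W\ne X$ and $x\in S$. By 1.3.2, $S$ is free at $x$. By 1.3.1, some local generator $h$ of its ideal has a free zero set. Each local branch of $W$ is critical at $x$, by (1) and because non-integrability loci are closed. So $h$ vanishes identically on no branch. Replacing $h$ by a power, we may assume that it is a universal denominator for $W$ at $x$.

Let $f$ be a weakly holomorphic germ on $W$, and write $f=f_1/h$ with $f_1\in\mathcal O_{X,x}$. Since $|f_1|\le C|h|$ on $W$, we have $|f_1|\le C(|h|+d_W)$ near $x$ on $X$. Let $g$ generate the ideal of $W$. For $L$ large, $f_1/h$ is then bounded on $\{|g|<|h|^L\}$.

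Choose $\eta>0$ such that $|h|^{-4L\eta}$ is $\mu_s$-integrable near $x$ for all $s<1$. Then choose $s$ so that (1) holds with $\delta=\eta$. Apply 1.1.1 to $f_1/h$ with $a=\log|g|^2$, $b=L\log|h|^2$ and $\psi=\eta a$. By (1), the resulting holomorphic function $F$ equals $f$ on $W\setminus\{h=0\}$. So $f$ is holomorphic. ∎

### §1.4 Proof of the Main Theorem

We may assume $k=\dim W\geq1$. For $\varepsilon\geq0$, let $\mathcal P_\varepsilon$ be the set of quasi-psh functions $u\le0$ on $W_{\rm reg}$ with $\beta+dd^cu\ge-\varepsilon\omega$. They extend to $\widetilde W$ with the same inequality.

By Theorem 0.3, $\mathcal P_\varepsilon\neq\emptyset$ for $\varepsilon>0$. Its regularized upper envelope $u_\varepsilon$ belongs to it and has supremum $0$. As $\varepsilon\downarrow0$, the $u_\varepsilon$ decrease on the compact manifold $\widetilde W$ to the largest element $u_0$ of $\mathcal P_0$. We set
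$$\Theta_W^{(\varepsilon)}=\beta+dd^cu_\varepsilon,\qquad\Theta_W=\beta+dd^cu_0 .$$
Then $\Theta_W^{(\varepsilon)}\to\Theta_W\geq 0$. With $w$ as in 0.3 we have
$$u_\varepsilon\ge w-\sup w\qquad\text{whenever }C\delta\le\varepsilon.\tag{8}$$

#### §1.4.A The critical exponents

Let $x\in W$ be an lc point. Choose neighbourhoods $U'\Subset U\Subset X\setminus N$ of $x$, and numbers $0<q<q'<1$. By (8) and 0.3, for small $\delta$ we have
$$e^{-qu_\varepsilon}\le C_\delta\, d_S^{-C\delta}(\mathcal M\mu_s)^q\qquad\text{on }W_{\rm reg}\cap U'.$$
By 1.1.4, $\mathcal M\mu_s\in L^{q'}(\sigma)$. For $\delta$ small enough, Hölder's inequality shows that $e^{-qu_\varepsilon}$ is integrable near $x$. This proves (1) of the Main Theorem.

Suppose now that $C_x(\varphi)=1$ and that $W$ is the smallest center through $x$. Let $Z\subsetneq W$ be the union of $S$ and the image of the zero set of the multiplier ideal of $2u_0$ on $\widetilde W$. For some $M>0$,
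$$\int_We^{-2u_\varepsilon}d_Z^M\,d\sigma\le\int_We^{-2u_0}d_Z^M\,d\sigma<\infty\qquad(\varepsilon\ge0).\tag{9}$$

By 1.3.2, $Z$ is free at $x$. The sets $N(\varphi+\eta\psi_Z)$ are closed. So there are $\eta_0>0$ and a fixed neighbourhood $U$ of $x$ such that $\int_Ud_Z^{-\eta_0}d\mu_s<\infty$ for all $s<1$. Take $U'\Subset U$ containing $x$, and fix $\eta>0$ small enough for 1.1.4, with $L\eta\le\eta_0$. Since $d_S\ge d_Z$, (8), 0.3 and 1.1.4 give, for $q<1$ and $\delta$ small,
$$\int_{W\cap U'}e^{-qu_\varepsilon}d_Z^{-\eta/2}\,d\sigma\le C_q\Big(e^{\sup w}\int_Ud_Z^{-\eta_0}\,d\mu_s\Big)^q<\infty.\tag{10}$$
Here $C_q$ does not depend on $\varepsilon$ or $\delta$.

Put $t=\eta/(\eta+2M)$. Hölder's inequality between (9) and (10) shows that $\exp\big(-((1-t)q+2t)u_\varepsilon\big)$ is integrable near $x$. Letting $q\to1$ gives
$$C_x(W,\Theta_W^{(\varepsilon)})\ge1+t .$$

#### §1.4.B Removing the loss

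*Case (i).* It suffices to bound the right side of (10) independently of $\delta$. Monotone convergence then gives the finiteness in (10) for $u_0$, and the same Hölder argument applies.

Take a log resolution $\tau$ of a neighbourhood of $W$ such that, locally and uniformly in $s$,
$$\tau^*\mu_s\asymp\prod|y_i|^{2(A_i-sb_i-1)}d\lambda,\qquad|\mathcal I_Z|\circ\tau\asymp\prod|y_i|^{c_i},$$
with $A_i>0$. Consider the divisors $\{y_i=0\}$ which meet $\tau^{-1}(x)$. They satisfy $A_i\ge b_i$, since $x$ is lc. Those with $A_i=b_i$ satisfy $c_i=0$, since $Z$ is free.

Let $\kappa\ge1$ be the largest number of divisors with $A_i=b_i$ passing through one point of $\tau^{-1}(x)$. If $\eta_0$ and $U$ were chosen small enough, then
$$\int_Ud_Z^{-\eta_0}\,d\mu_s\le C(1-s)^{-\kappa}.\tag{11}$$

Let $G$ be a connected component, meeting $\tau^{-1}(x)$, of an intersection of $\kappa$ such divisors. Locally $G=\{y_1=\dots=y_\kappa=0\}$, and $d_{\tau(G)}\circ\tau\le C\max_{i\le\kappa}|y_i|$. The formula for $\tau^*\mu_s$ shows that $\tau(G)$ is critical at $x$. By 1.3.1 the compact analytic set $\tau(G)\cap W$ is critical at $x$, so it equals $W$ by 1.3.2.

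Thus every $z\in W$ has a preimage in $G$. Let $f$ be holomorphic on $B(z,r_0)$. Apply the mean value inequality to $f\circ\tau$ on a polydisc of fixed size around that preimage. Integration in $y_1,\dots,y_\kappa$ contributes a factor comparable to $(1-s)^{-\kappa}$. In the other variables we may use circles which stay away from $y_i=0$. Since $G\cap\tau^{-1}(W)$ is compact, we obtain
$$\int_{B(z,r_0)}|f|^2d\mu_s\ge c(1-s)^{-\kappa}|f(z)|^2$$
with $c$ independent of $z$ and $s$. The second estimate in 0.3 now gives $e^{\sup w}\le C(1-s)^\kappa$. Together with (11), this is the required bound.

*Case (ii).* Let $u'\le0$ satisfy $\beta+dd^cu'\ge c\,\omega$. For $0<\lambda<1$ and $\varepsilon=\lambda c$, the function $(1-\lambda)u_\varepsilon+\lambda u'$ lies in $\mathcal P_0$. Hence $u_0\ge u_\varepsilon+\lambda u'$. By Skoda's theorem on $\widetilde W$, some positive power of $e^{-u'}$ is integrable. Since $t$ does not depend on $\varepsilon$, Hölder's inequality and $\lambda\to0$ give $C_x(W,\Theta_W)\ge1+t$.

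#### §1.4.C Rational singularities

Let $V$ be a small normal Stein neighbourhood of $x$ in $W$, and put $\widetilde V=\pi^{-1}(V)$. This is a holomorphically convex Kähler manifold. The extended form $\operatorname{Ric}(\omega|_W)$ is the curvature of a smooth metric on $R-K_{\widetilde W}$. Twist this metric by the weight
$$\psi=u_1+\eta\ell+A|y|^2,$$
where $y$ denotes ambient coordinates. For $A$ large, the curvature is at least $\eta\widetilde\omega$. For $\eta>0$ small, $e^{-\psi}\sigma$ is integrable, because $C_x(W,\Theta_W^{(1)})>1$.

Hence $s_R$ belongs to the multiplier ideal $\mathcal J$ of $\psi$ on $\widetilde V$, and $\mathcal F=\mathcal O(R)\otimes\mathcal J$ satisfies $\mathcal O_{\widetilde V}\subset\mathcal F\subset\mathcal O(R)$. Since $V$ is normal, $R$ is exceptional and $\pi_*\mathcal F=\mathcal O_V$. Nadel's vanishing theorem gives $R^i\pi_*\mathcal F=0$ for $i>0$. So $\mathcal O_V\to R\pi_*\mathcal O_{\widetilde V}$ has a left inverse.

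We conclude as Kovács does in [19]. By duality and Grauert–Riemenschneider vanishing, the dualizing complex of $V$ is a direct summand of $\pi_*K_{\widetilde V}[k]$. The sheaf $\pi_*K_{\widetilde V}$ is torsion-free of rank one. Therefore $V$ is Cohen–Macaulay with dualizing sheaf $\pi_*K_{\widetilde V}$, which means that its singularities are rational. This completes the proof of the Main Theorem, granting Theorem 2.1. ∎

### §1.5 The loss is necessary

We prove Theorem 0.2. The threefold is the one used for another purpose in [6, Example 5.4].

Let $0\to\mathcal O\to\mathcal V\to\mathcal O\to0$ be a nonsplit extension on an elliptic curve, and let $\mathcal A$ be an ample line bundle on that curve. With projective bundles of quotients, put
$$\Gamma=\mathbb P(\mathcal O)\subset W=\mathbb P(\mathcal V)\subset X=\mathbb P(\mathcal V\oplus\mathcal A),\qquad\mathcal L=\mathcal O_X(1).$$
Then $\mathcal L|_W=\mathcal O_W(\Gamma)$. By [10, Example 1.7], $[\Gamma]$ is the only closed positive current in its class on $W$.

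The bundle $\mathcal L$ is nef, and it is big because $\mathcal L^3=\deg\mathcal A>0$. Choose an effective $\mathbb Q$-divisor $D$ with $\mathcal L-D$ ample. Then $\mathcal L-D/j$ is ample for every $j\ge1$. So a positive current $T\in c_1(\mathcal L)$ with minimal singularities has Lelong numbers at most those of $D/j$ for all $j$, and they all vanish. By Skoda's theorem, $e^{-\phi}\in L^p_{\rm loc}$ for every local potential $\phi$ of $T$ and every $p<\infty$.

Take $\Theta=[W]+mT$. By Hölder's inequality it is lc everywhere, and clearly $W$ is a center. Let $Z\subsetneq W$ be analytic. Locally write $W=\{y_3=0\}$, and choose $h(y_1,y_2)\not\equiv0$ vanishing on $Z$. For a fixed small $\eta>0$ and each $s<1$, the function $|y_3|^{-2s}|h|^{-\eta}$ lies in $L^p_{\rm loc}$ for some $p>1$. By Hölder's inequality again, $Z$ is free. So $W$ is the smallest center through each of its points.

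By adjunction, the adjoint class is $m\{\Gamma\}$. Its only positive current is $m[\Gamma]$. ∎

**1.5.1 Remark.** Our method needs the klt reference pair $(X,\Delta)$, so it does not recover [11] for general log canonical ambient spaces. It also does not split $\Theta_W$ into a discriminant and a nef moduli part, as [15] and [16] do in their settings.

## §2. A uniform Łojasiewicz inequality

It remains to prove the following auxiliary statement. Compactness plays a real role in it: compare the local example of Guan and Li [13], where jumping numbers accumulate.

**2.1 Theorem.** *Let $\psi$ be quasi-psh on $X$. Then $N(\psi)$ is analytic, and there is $M>0$ such that $d_{N(\psi)}^M\,e^{-s\psi}\in L^1(\mu_0)$ for all $0<s<1$.*

*Proof.* Put $\mathfrak a_s=\mathcal I(s\psi)$. These ideals decrease with $s$, and $N(\psi)$ is the union of their zero sets. We write $|\mathfrak a_s|$ for the norm of a system of local generators. Constants with a subscript $s$ may depend on $s$.

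**Step 1.** *There are functions $v_s=\log|\mathfrak a_s|^2+O_s(1)$ with $dd^cv_s\ge-C\omega$, where $C$ is independent of $s$.*

This is Demailly's gluing of Bergman kernels [7]. Let $K$ be the kernel of $e^{-s\psi}\mu_0$. Cover $X$ by open sets $\Omega_j'\Subset\Omega_j$, with $\Omega_j$ charts. Since admissible measures dominate $c\,\omega^n$, the function $|y-z|^{-2n}$ is never integrable near $z$. So 1.1.3 gives, for small $r$,
$$K(\Omega_j,z)\le K(B(z,r),z)\le C_r\,K(\Omega_j,z)\qquad(z\in\Omega_j'),\tag{12}$$
with $C_r$ independent of $s$. The psh functions $\log K(\Omega_j,\cdot)$ therefore differ on overlaps by a bound independent of $s$. We glue them by a maximum with cut-off functions, as in Step 5 of §1.2.

Local generators of $\mathfrak a_s$ are $L^2$ on small balls, so (12) gives $K(\Omega_j,\cdot)\ge c_s|\mathfrak a_s|^2$ locally. Conversely, every $L^2$ holomorphic function $f$ on $\Omega_j$ is a section of $\mathfrak a_s$, so $|f|/|\mathfrak a_s|$ is bounded on compact sets. The uniform boundedness principle gives the reverse inequality.

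**Step 2.** *Let $V\subset X$ be an irreducible analytic set on which no $\mathfrak a_s$ vanishes identically. Then there are an analytic set $V'\subsetneq V$ and $M'$ such that $|\mathfrak a_s|\ge c_s\,d_{V'}^{M'}$ on $V$ for all $s<1$.*

This is clear if $V$ is a point. Otherwise let $\tau:\widetilde V\to V$ be a resolution. Normalize $v_s\circ\tau$ to have supremum $0$. Along a sequence $s\to1$, these functions converge in $L^1$ to a quasi-psh function $v$.

Fix $s$. For $s'\ge s$ we have $v_{s'}\le\log|\mathfrak a_s|^2+O_{s'}(1)$. On a principalization of $\mathfrak a_s\mathcal O_{\widetilde V}$, this is a lower bound for generic Lelong numbers along finitely many divisors. Such a bound passes to the limit, so $v\le\log|\mathfrak a_s|^2\circ\tau+O_s(1)$.

By Skoda's division theorem, the multiplier ideal $\mathfrak b\ne0$ of $(n+2)v$ on $\widetilde V$ is contained in every $\mathfrak a_s\mathcal O_{\widetilde V}$. Let $V'$ be the image of the zero set of $\mathfrak b$. The claim follows from the Nullstellensatz and the Łojasiewicz inequality.

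**Step 3.** Consider the analytic sets $Y\subset X$ for which there is $M$ such that
$$|\mathfrak a_s|\ge c_s\,d_Y^M\quad\text{on }X\qquad\text{for all }s<1.\tag{13}$$
The set $Y=X$ qualifies. By compactness there is a minimal such $Y$, and clearly $N(\psi)\subset Y$.

Suppose that no $\mathfrak a_s$ vanishes identically on some irreducible component $V$ of $Y$. Let $Y'\subsetneq Y$ be the union of the other components and the set $V'$ of Step 2. For $y\in X$, let $y'\in Y$ be a nearest point. If $y'\notin V$, then $d_{Y'}(y)=d_Y(y)$. If $y'\in V$, then, since $|\mathfrak a_s|$ is Lipschitz,
$$d_{Y'}(y)\le d_Y(y)+d_{V'}(y')\le d_Y(y)+C_s\big(|\mathfrak a_s|(y)+d_Y(y)\big)^{1/M'}\le C_s|\mathfrak a_s|(y)^{1/(MM')},$$
where we have taken $M,M'\ge1$. So $Y'$ also satisfies (13), which contradicts minimality.

Thus every component of $Y$ lies in the zero set of some $\mathfrak a_s$, and $Y=N(\psi)$. Since $|\mathfrak a_s|^2e^{-s\psi}$ is $\mu_0$-integrable, (13) proves the theorem. ∎
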